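\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm,bottom=3.5cm,right=2.5cm,left=2.5cm]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\per}{{\rm per}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator*{\av}{av}
\newtheorem{prop}{Proposition}[section]
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Uniform counting in Littlewood's conjecture]{Uniform counting in Littlewood's conjecture, with a superlinear bound for the exceptional set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

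\begin{abstract}
Let $0<\gamma<1$. We prove that, for all $(\alpha,\beta)\in\R^2$ outside a set of Hausdorff dimension at most $\min\{2\gamma,C\gamma^{1+\eta}\}$, the inequality $n\langle n\alpha\rangle\langle n\beta\rangle<\varepsilon$ has at least $2\gamma\varepsilon(\log N)^2$ solutions $n\le N$ whenever $\varepsilon\le1$ and $\varepsilon\log N$ is large. Here $C,\eta>0$ are absolute constants. Thus the dimension is smaller than any fixed multiple of $\gamma$ as $\gamma\to0$, and $\varepsilon$ may be as small as a constant multiple of $1/\log N$. Usuki had obtained the dimension bound $15\sqrt\gamma$, for fixed $\varepsilon$ and with fewer solutions. The proof replaces measure rigidity by a structure theorem for the entropy of long pieces of diagonal orbits in $\SL(3,\R)/\SL(3,\Z)$, and combines it with a large deviation estimate.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Littlewood's conjecture and the main results}

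Let $\langle x\rangle$ be the distance from $x\in\R$ to $\Z$. The following problem dates from about 1930.

\begin{conj}[Littlewood]
Every $(\alpha,\beta)\in\R^2$ satisfies $\liminf_{n\to\infty}n\langle n\alpha\rangle\langle n\beta\rangle=0$.
\end{conj}

Cassels and Swinnerton-Dyer \cite{CSD55} verified it for pairs in a cubic field. Einsiedler, Katok and Lindenstrauss \cite{EKL06} proved that the exceptions form a set of Hausdorff dimension zero. Our subject is the number of solutions,
$$
L_{\alpha,\beta}(N,\varepsilon)=\#\{n\in\N : n\le N,\ n\langle n\alpha\rangle\langle n\beta\rangle<\varepsilon\}.
$$
For fixed $\varepsilon$ and almost every pair, a theorem of Wang and Yu \cite{WY81} gives
\begin{equation}\label{typical}
L_{\alpha,\beta}(N,\varepsilon)\sim2\varepsilon(\log N)^2 .
\end{equation}
Bj\"orklund, Fregoli and Gorodnik \cite{BFG22} study almost every pair when $\varepsilon$ shrinks with $N$. For each badly approximable $\alpha$ and a set of $\beta$ of full dimension, \cite{PVZZ22} finds $\gg\log\log N$ solutions $n\le N$ of $n\langle n\alpha\rangle\langle n\beta\rangle\le1/\log n$. Lower bounds valid outside a set of small dimension are due to Usuki.

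\begin{thm}[\cite{Usu22,Usu24}]\label{usuki}
Let $0<\gamma<1/2$. Outside a set of pairs of Hausdorff dimension at most $15\sqrt\gamma$, for each small fixed $\varepsilon$ and all large $N$,
$$
L_{\alpha,\beta}(N,\varepsilon)\gg\gamma\varepsilon\log N,\qquad\text{and indeed}\qquad L_{\alpha,\beta}(N,\varepsilon)\gg\gamma\frac{(\log N)^2}{(\log\log N)^2}.
$$
\end{thm}

The first bound is the main theorem of \cite{Usu22}, and the second is its refinement in \cite{Usu24}. We prove the following.

\begin{thm}\label{main}
There are absolute constants $C,\eta>0$ with the following property. For each $0<\gamma<1$ there is a set $Z(\gamma)\subset\R^2$ with
$$
\dim_HZ(\gamma)\le\min\{2\gamma,\ C\gamma^{1+\eta}\}
$$
such that every $(\alpha,\beta)\notin Z(\gamma)$ satisfies, for some $K=K(\alpha,\beta,\gamma)$ and all $N\geq2$,
$$
L_{\alpha,\beta}(N,\varepsilon)\ge\gamma\cdot2\varepsilon(\log N)^2\qquad\text{whenever}\quad \frac K{\log N}\le\varepsilon\le1 .
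$$
\end{thm}

Intersecting the sets $Z(\gamma)$ gives a single exceptional set.

\begin{cor}\label{cor}
For every $(\alpha,\beta)$ outside a set of Hausdorff dimension zero there is $K>0$ such that $L_{\alpha,\beta}(N,\varepsilon)\ge K^{-1}\varepsilon(\log N)^2$ whenever $K/\log N\le\varepsilon\le1$. In particular, for all large $N$, at least $\log N$ integers $n\le N$ satisfy $n\langle n\alpha\rangle\langle n\beta\rangle<K/\log N$.
\end{cor}

Theorem \ref{main} strengthens Theorem \ref{usuki} in three ways. The exponent of $\gamma$ in the dimension bound rises from $1/2$ to more than $1$. The count is the proportion $\gamma$ of the typical value (\ref{typical}). Finally, the estimate is uniform in $\varepsilon$ down to $K/\log N$. This range is optimal up to a factor $\log\log N$: by Badziahin \cite{Bad13}, the pairs with $L_{\alpha,\beta}(N,c/(\log N\log\log N))=0$ for some $c>0$ and all large $N$ form a set of dimension $2$.

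Our $\eta$ is small, and we do not claim that the dimension bound is sharp. We have not been able to decide whether $Z(\gamma)$ can be taken of dimension zero for some fixed $\gamma>0$.

\subsection{The diagonal action and the number of solutions}

Let $G=\SL(3,\R)$, and let $X=G/\SL(3,\Z)$ be the space of unimodular lattices in $\R^3$, with Haar probability measure $m_X$. For $x\in X$, let $\lambda(x)$ be the least sup norm of a nonzero vector of $x$. For matrices we use the submultiplicative norm $\|g\|=3\max|g_{ij}|$. Put
$$
\fa=\{p\in\R^3:p_1+p_2+p_3=0\},\qquad a_p={\rm diag}(e^{p_1},e^{p_2},e^{p_3}).
$$
We identify $(s,t)\in\R^2$ with $(-s-t,s,t)\in\fa$, and $|Q|$ is the area of $Q\subset\fa$ with respect to $ds\,dt$. The norm on $\fa$ is $\|p\|=\max_{i,j}(p_i-p_j)$. Its closed ball $D(p,\ell)$ is a hexagon of area $\ell^2$. Let
$$
\Delta=\{s,t\ge0,\ s+t\le1\},\qquad
\tau_{\alpha,\beta}=\begin{pmatrix}1&0&0\\ \alpha&1&0\\ \beta&0&1\end{pmatrix},\qquad x_{\alpha,\beta}=\tau_{\alpha,\beta}\Z^3,
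$$
and let $\Delta^\circ$ be the interior of $\Delta$.

If $v\in\R^3$ has no zero coordinate, there is a unique $p(v)\in\fa$ for which the coordinates of $a_{p(v)}v$ have equal absolute values. Let $\cN_\varepsilon(x,Q)$ be the number of pairs $\pm v\in x$ with $0<|v_1v_2v_3|<\varepsilon$ and $p(v)\in Q$. These conditions define a region of volume $8\varepsilon|Q|$. So the mean value formulas of Siegel \cite{Sie45} and Rogers \cite{Rog55} give, for bounded Borel $Q$ and $V=4\varepsilon|Q|$,
\begin{equation}\label{moments}
\int\cN_\varepsilon(x,Q)\,dm_X=V,\qquad\int\cN_\varepsilon(x,Q)^2\,dm_X\ll V+V^2 .
\end{equation}
If $\varepsilon\le1$ and $Q\subset T\Delta\cap\{s,t\ge1\}$, every counted vector has $|v_1|\le e^T$ and $|v_2|,|v_3|<1/2$. In that case
\begin{equation}\label{dani}
\cN_\varepsilon(x_{\alpha,\beta},Q)\le L_{\alpha,\beta}(e^T,\varepsilon).
\end{equation}
The count is stable under perturbation. Suppose that $\|a_pga_{-p}-1\|\le\delta\le1/3$ for all $p\in Q$. If $p(v)\in Q$, then $g$ multiplies each coordinate of $v$ by a factor in $[1-\delta,1+\delta]$. Hence
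\begin{equation}\label{stable}
\cN_\varepsilon(x,Q)\le\cN_{(1+\delta)^3\varepsilon}\bigl(gx,\,Q+D(0,1)\bigr).
\end{equation}

\subsection{The entropy of a family of orbits}

Let $T$ be large, and put
$$
\rho=T^{-20},\qquad X_T=\{x\in X:\lambda(a_px)\ge T^{-3}\text{ for all }p\in T\Delta\}.
$$
Compact subsets of $\fa$ are always assumed nonempty. For such a set $Q$ define
$$
r_{ij}(Q)=\max_{p\in Q}(p_i-p_j),\qquad r(Q)=(r_{ij}(Q))_{i\ne j}\in\R^6,\qquad\per(Q)=\sum_{i\ne j}r_{ij}(Q),
$$
$$
\|g\|_Q=\max_{p\in TQ}\|a_pga_{-p}\|=3\max_{i,j}|g_{ij}|e^{Tr_{ij}(Q)},\qquad B_Q(\delta)=\{g\in G:\|g-1\|_Q\le\delta\}.
$$
The sets $B_Q(\delta)x$ are Bowen balls. For small $\delta$ we have the following elementary facts.
\begin{itemize}
\item[(B1)] If $g_1,g_2\in B_Q(\delta)$, then $g_1^{\pm1}g_2^{\pm1}\in B_Q(3\delta)$. Also $B_Q(\delta)\cap B_{Q'}(\delta)=B_{Q\cup Q'}(\delta)$.
\item[(B2)] The Haar measure of $B_Q(\delta)$ is $\asymp\delta^8e^{-T\per(Q)}$.
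\item[(B3)] If $\lambda(x)\ge T^{-3}$, then $x$ has a basis of vectors of norm $O(T^6)$, by Minkowski's second theorem. Consequently $g\mapsto gx$ is injective on $B_Q(T^{-10})$ for all $x\in X_T$ and $Q\subset\Delta$.
\end{itemize}

The next theorem is the dynamical part of the proof. In it $T$ runs through a sequence tending to infinity, and the index of the sequence is suppressed.

\begin{thm}\label{structure}
For each $T$ in the sequence, let $\nu_0$ be a probability measure on $X_T$. After passing to a subsequence, there are Borel sets $F\subset X_T$ with $\nu_0(F)=e^{-o(T)}$, a function $h$ on the compact subsets of $\Delta$, and a Borel set $E\subset\Delta$, with $h$ and $E$ independent of $T$, such that the following hold.
\begin{enumerate}
\item[(i)] Let $\nu$ be the normalized restriction of $\nu_0$ to $F$. For each compact $Q\subset\Delta$,
$$\nu(B_Q(\rho)x)=e^{-Th(Q)+o(T)}\quad\text{uniformly in }x\in F.$$
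\item[(ii)] For almost every $p\in\Delta$ and every compact $Q\subset\fa$,
$$\lim_{\ell\downarrow0}h(p+\ell Q)/\ell=1_E(p)\,\per(Q).$$
\item[(iii)] For almost every $r\in(0,1)$, the segment $S_r=\Delta\cap\{s+t=r\}$ satisfies
$$h(S_r)\le4\int_0^r1_E(s,r-s)\,ds.$$
\item[(iv)] For each compact convex $Q\subset\Delta^\circ$ we have $h(Q)\le C_Q|E|^{1+\eta}$. Here $C_Q$ depends only on $Q$, and $\eta>0$ is absolute.
\end{enumerate}
\end{thm}

Part (ii) says that the local entropy is either zero or maximal. It is a finite-scale counterpart of the measure classification in \cite{EKL06}, which we do not use. Its proof follows the division into high and low entropy cases from \cite{EK03,EKL06}. The first case is handled by Bourgain's projection theorem; the use of projection theorems to increase dimension in homogeneous dynamics is familiar from \cite{BFLM11,LM23}. The second case is handled by counting cubic units, an argument related to the exclusion of exceptional returns in \cite{EKL06}. Part (iv) is a self-improvement of a Poincar\'e inequality, in the spirit of \cite{KZ08}, and uses Widman's hole-filling device.

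Section \ref{sec2} deduces Theorem \ref{main} from Theorem \ref{structure}, which is proved in Section \ref{sec3}.

\section{Entropy of orbits and Littlewood's inequality}\label{sec2}

\subsection{Families of pairs with few solutions}

Let $\bp(i,j)$ be the point $p\in\fa$ with $p_1-p_2=i$ and $p_1-p_3=j$. A \emph{square of side $R$} is a translate of $\bp([0,R]^2)$. The following large deviation estimate turns maximal entropy into solutions.

\begin{thm}\label{ld}
For each $0<\kappa<1$ there is $c>0$ such that the following holds for all large $R$. If $1/R\le\varepsilon\le1$ and $Q$ is a square of side $R$, then
$$
m_X\Bigl\{x:\ \min_{p\in Q}\lambda(a_px)\ge R^{-4},\quad \cN_\varepsilon(x,Q)\le(1-\kappa)\,4\varepsilon|Q|\Bigr\}\le e^{-cR}.
$$
\end{thm}

We prove it in Subsections \ref{sub22} and \ref{sub23}. First we derive the main theorem from it and Theorem \ref{structure}.

\begin{proof}[Proof of Theorem \ref{main}]
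Let $Q_*\subset\Delta^\circ$ be the triangle with vertices $(\frac16,\frac16)$, $(\frac23,\frac16)$, $(\frac16,\frac23)$, and put $C=C_{Q_*}$. Define $Z(\gamma)$ to be the set of pairs for which no $K$ works. It is $\Z^2$-periodic. Fix $\gamma<\gamma'<1$ and
\begin{equation}\label{dlarge}
d>\min\{2\gamma',C\gamma'^{\,1+\eta}\}.
\end{equation}
It suffices to show that $Z(\gamma)\cap[0,1]^2$ has zero Hausdorff content $\mathcal H^d_\infty$.

For integers $1\le j\le T$, consider the compact set
$$
Z_{T,j}=\{(\alpha,\beta)\in[0,1]^2:L_{\alpha,\beta}(e^T,j/T)\le2\gamma'jT\}.
$$
Rounding $\log N$ and $\varepsilon$ downwards shows that $Z(\gamma)\cap[0,1]^2\subset\bigcup_{T\ge j\ge j_0}Z_{T,j}$ for every $j_0$. So we are done if $\mathcal H^d_\infty(Z_{T,j})\le T^{-3}$ whenever $j$ is large. Suppose this fails along a sequence with $j\to\infty$, and put $\varepsilon=j/T$. By Frostman's lemma, $Z_{T,j}$ carries a probability measure giving mass $O(T^3r^d)$ to each ball of radius $r$. Let $\nu_0$ be its image under $(\alpha,\beta)\mapsto x_{\alpha,\beta}$.

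\smallskip
\emph{Step 1: $\nu_0$ is carried by $X_T$.} As in \cite{Usu24}, we use multiples of a short vector. Suppose that $(\alpha,\beta)\in Z_{T,j}$, that $p\in T\Delta$, and that a nonzero $v\in x_{\alpha,\beta}$ has $\|a_pv\|_\infty<T^{-3}$. Then $n=|v_1|$ is a positive integer. For $1\le k\le3T^2$ we have $kn\le e^T$ and $kn\langle kn\alpha\rangle\langle kn\beta\rangle<27T^{-3}<\varepsilon$. This gives $3T^2$ solutions, contrary to the definition of $Z_{T,j}$.

Let $F,\nu,h,E$ be given by Theorem \ref{structure}. We may assume that $F$ lies in the image of $Z_{T,j}$.

\smallskip
\emph{Step 2: $|E|\le\gamma'/2$.} Fix $0<\kappa<1/2$, and let $c$ be given by Theorem \ref{ld}. By (ii) and Vitali's covering theorem, there are finitely many disjoint squares $Q\subset\Delta^\circ$, of total area at least $|E|-\kappa$, each satisfying $h(Q)\ge\per(Q)-c\ell/2$, where $\ell$ is its side. For such a square put
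$$
F_Q=\{x\in F:\cN_\varepsilon(x,TQ)\le(1-2\kappa)\,4\varepsilon T^2|Q|\}.
$$
We claim that $\nu(F_Q)\to0$. Otherwise pass to a subsequence on which $\nu(F_Q)$ is bounded below. Take a maximal family of disjoint sets $B_Q(\rho/3)x$ with $x\in F_Q$. The corresponding sets $B_Q(\rho)x$ cover $F_Q$, so by (i) the family has at least $e^{Th(Q)-o(T)}$ members. By (B2) and (B3), its union $Y$ satisfies
$$m_X(Y)\ge e^{-c\ell T/2-o(T)}.$$
Let $Q'$ be the square of side $R=\ell T-2$ concentric with $TQ$, and let $\varepsilon'=(1+3\rho)^{-3}\varepsilon$. Since $j\to\infty$, we have $\varepsilon'\ge1/R$ eventually. By (\ref{stable}), every $y\in Y$ satisfies $\cN_{\varepsilon'}(y,Q')\le(1-\kappa)4\varepsilon'|Q'|$ for large $T$. Also $\lambda(a_py)\ge T^{-3}/2\ge R^{-4}$ on $Q'$. Theorem \ref{ld} gives $m_X(Y)\le e^{-cR}$, a contradiction.

So for large $T$ some $x\in F$ lies in none of the sets $F_Q$. By (\ref{dani}),
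$$(1-2\kappa)\,4\varepsilon T^2(|E|-\kappa)\le2\gamma'\varepsilon T^2 .$$
Now let $\kappa\to0$.

\smallskip
\emph{Step 3: if a compact set $Q\subset\Delta$ meets both lines $s=0$ and $t=0$, then}
\begin{equation}\label{hlower}
h(Q)\ge d\min\{r_{21}(Q),r_{31}(Q)\}.
\end{equation}
Let $x,gx\in F$ with $g\in B_Q(\rho)$, and take $p\in TQ$ with $s=0$. Both $a_px$ and $a_pgx$ contain the basis vector $e_2$. So $a_pga_{-p}e_2-e_2$ is a vector of $a_pgx$ of norm at most $\rho$, and it must vanish. Thus $ge_2=e_2$, and likewise $ge_3=e_3$. It follows that $g=\tau_{\alpha',\beta'}$ with $|\alpha'|\le e^{-Tr_{21}(Q)}$ and $|\beta'|\le e^{-Tr_{31}(Q)}$. The lattice $x_{\alpha,\beta}$ determines $(\alpha,\beta)$ modulo $\Z^2$, so the Frostman bound and (i) give (\ref{hlower}).

\smallskip
\emph{Step 4: conclusion.} By (\ref{hlower}), $h(S_r)\ge2dr$. Integrating (iii) over $0<r<1$ gives $d\le4|E|\le2\gamma'$.

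Next, adding the points $(\frac12,0)$ and $(0,\frac12)$ to $Q_*$ does not change $r(Q_*)$, and hence does not change $h(Q_*)$. So (\ref{hlower}) and (iv) give $\frac32d\le h(Q_*)\le C\gamma'^{\,1+\eta}$. These two bounds contradict (\ref{dlarge}).
\end{proof}

\subsection{Equidistribution of product measures}\label{sub22}

Write $a(i,j)=a_{\bp(i,j)}$. For $\xi\in\R^2$, let $u(\xi)$ be the matrix with first row $(1,\xi_1,\xi_2)$ whose other rows are those of the identity. Then $a(i,j)u(\xi)=u(e^i\xi_1,e^j\xi_2)a(i,j)$.

For $f\in C_c^\infty(X)$ put $\cS(f)=\max_{\mathcal D}\sup_x\lambda(x)^{-l}|\mathcal Df(x)|$. Here $l$ is a large fixed integer, and $\mathcal D$ runs over the monomials of degree at most $l$ in a basis of the Lie algebra of $G$. We have $\cS(ff')\ll\cS(f)\cS(f')$ and $\cS(f\circ g)\ll\|g\|^{O(1)}\cS(f)$.

We use two known estimates, which hold with absolute constants $c_1,C_1>0$. The first is exponential multiple mixing \cite[Theorem 1.1]{BEG20}: for $2\le k\le4$,
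\begin{equation}\label{mixing}
\Bigl|\int\prod_{i=1}^kf(g_ix)\,dm_X-\Bigl(\int f\,dm_X\Bigr)^k\Bigr|\ll\cS(f)^k\Bigl(\min_{i\ne j}\|g_ig_j^{-1}\|\Bigr)^{-c_1}.
\end{equation}
The second is equidistribution of expanding horospheres: for fixed $\omega\in C_c^\infty(\R^2)$, all $z\in X$ and all $M\geq0$,
\begin{equation}\label{horo}
\Bigl|\int\omega(\xi)f(a(M,M)u(\xi)z)\,d\xi-\int\omega\int f\,dm_X\Bigr|\ll_\omega\lambda(z)^{-C_1}\cS(f)e^{-c_1M}.
\end{equation}
This is \cite[Theorem 2.3]{KM12}, with the dependence on $f$ given by its proof. One applies it to a partition of unity at a scale $\asymp\lambda(z)^3e^{-c'M}$ with $c'$ small, which is allowed by \cite[Proposition 3.5]{KM12}.

\begin{lem}\label{bilinear}
There is an absolute constant $0<\delta_0<1/2$ such that the following holds for large $M$. Let $\lambda(z)\ge e^{-\delta_0M}$, let $f\in C_c^\infty(X)$ be real with $\cS(f)\le e^{\delta_0M}$, and put $f_0=f-\int f\,dm_X$. Then all measurable $\phi_1,\phi_2:[0,1]\to[0,1]$ satisfy
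$$
\Bigl|\int_{[0,1]^2}f_0(a(M,M)u(\xi)z)\,\phi_1(\xi_1)\phi_2(\xi_2)\,d\xi\Bigr|\le e^{-\delta_0M}.
$$
\end{lem}

\begin{proof}
Call the integral $I$, and extend $\phi_1,\phi_2$ by zero. Let $0<\sigma<1/2$, and let $y_1,y_2,y_1',y_2'$ be independent and uniform in $[0,e^{2\sigma M}]$. Shift $\xi$ by $e^{-M}(y_1,y_1')$ and average over the shift. For each fixed $\xi\in[-1,1]^2$, two applications of the Cauchy--Schwarz inequality in the shifts remove $\phi_1$ and $\phi_2$. With H\"older's inequality in $\xi$, this gives
$$
I^4\ll\E\int\omega(\xi)\Psi(a(M,M)u(\xi)z)\,d\xi,\qquad\Psi(x)=\prod_{i,j=1}^2f_0(u(y_i,y_j')x).
$$
Here $\omega\ge1_{[-1,1]^2}$ is a fixed smooth cutoff, which can be inserted because $\E\Psi\ge0$ pointwise.

The function $\Psi$ is a constant plus a function in $C_c^\infty(X)$ of norm $e^{O(\sigma+\delta_0)M}$. So (\ref{horo}) gives
$$I^4\ll\E\Bigl|\int\Psi\,dm_X\Bigr|+e^{(O(\sigma+\delta_0)-c_1)M}.$$
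With probability $1-O(e^{-\sigma M})$, both $|y_1-y_2|$ and $|y_1'-y_2'|$ exceed $e^{\sigma M}$. In that case, expanding the product and using (\ref{mixing}) gives $|\int\Psi|\ll e^{(4\delta_0-c_1\sigma)M}$. In every case $|\Psi|\ll e^{4\delta_0M}$. Choose first $\sigma$ and then $\delta_0$ small.
\end{proof}

\subsection{The large deviation estimate}\label{sub23}

\begin{proof}[Proof of Theorem \ref{ld}]
We have $\cN_\varepsilon(a_qx,Q)=\cN_\varepsilon(x,Q+q)$, so we may assume that $Q=\bp([0,R]^2)$. Put
$$
\kappa'=\kappa/20,\qquad m=\log\lceil R\rceil,\qquad W=\bp([0,m)^2),\qquad V=4\varepsilon|W|=\tfrac43\varepsilon m^2\ge1/R .
$$

\emph{Step 1: a test function.} Let $B=B_0(1+V)$, with $B_0$ large in terms of $\kappa$. Define
$$
f^*(x)=\min\bigl\{B,\ \cN_{(1-\kappa')\varepsilon}(x,\bp([2,m-2]^2))\bigr\}\cdot1_{\{\lambda(x)\ge e^{-m}\}}.
$$
By (\ref{moments}), truncation at $B$ lowers the integral by $O(V/B_0)$. The cutoff in $\lambda$ lowers it by $O(Be^{-3m})=o(V)$, by Siegel's formula. Let $f$ be the convolution of $f^*$ with a standard smooth probability density supported in $\{\|g-1\|\le e^{-2m}\}$. Using (\ref{stable}), for large $R$ we get
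$$
0\le f\le\min\{B,\cN_\varepsilon(\cdot,W)\},\qquad\int f\,dm_X\ge(1-3\kappa')V,\qquad\cS(f)\le e^{C_2m},
$$
with $C_2$ absolute. Fix an absolute integer $J$ with $\delta_0J\ge\max\{C_2,5\}$. Put
$$M=Jm,\qquad b=e^{2M}\in\N,\qquad n=\lfloor R/2M\rfloor-1 .$$

\emph{Step 2: reduction to one horosphere.} For $0\le i,j<n$ let $W_{ij}=W+\bp((2i+1)M,(2j+1)M)$. The sets $W_{ij}+\bp(k)$, with $k\in\{0,m,\dots,2M-m\}^2$, are disjoint subsets of $Q$ of total area $(1-o(1))|Q|$. So if $x$ lies in the set to be estimated, one of the $4J^2$ lattices $x'=a(k)x$ satisfies
\begin{equation}\label{bad}
\sum_{i,j}\cN_\varepsilon(x',W_{ij})\le(1-\kappa/2)n^2V,\qquad\lambda(a(2iM,2jM)x')\ge R^{-4}\quad(0\le i,j<n).
\end{equation}
By invariance of $m_X$ and Fubini's theorem, it suffices to prove the following for each $y\in X$: the set $\mathcal B$ of $\xi\in[0,1)^2$ for which $x'=u(\xi)y$ satisfies (\ref{bad}) has measure at most $e^{-2cR}$. Suppose that its measure is larger, and let $\xi$ be uniformly distributed on $\mathcal B$.

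\smallskip
\emph{Step 3: the digits of $\xi$ are nearly independent.} Let $\xi^{ij}$ be obtained by truncating $\xi_1$ to $i$ digits and $\xi_2$ to $j$ digits in base $b$. With $H$ denoting Shannon entropy, the deficits
$$\Lambda_{i,j}=(i+j)\log b-H(\xi^{ij})$$
lie in $[0,2cR]$. Conditionally on $\xi^{ij}$, consider the law of the next digits of $\xi_1$ and $\xi_2$. Regard it as a density $\pi$ on $[0,1)^2$ that is constant on the cells of the grid of mesh $1/b$. Let $\pi_1,\pi_2$ be its marginals, and put
$$
K_{ij}=\int\pi_1\log\pi_1+\int\pi_2\log\pi_2,\qquad I_{ij}=\int\pi\log\frac{\pi}{\pi_1\otimes\pi_2}.
$$
By the chain rule,
$$
\E K_{ij}=\Lambda_{i+1,j}+\Lambda_{i,j+1}-2\Lambda_{i,j},\qquad
\E I_{ij}=\Lambda_{i+1,j+1}-\Lambda_{i+1,j}-\Lambda_{i,j+1}+\Lambda_{i,j}.
$$
Summing over $0\le i,j<n$, we obtain
\begin{equation}\label{telescope}
\sum_{i,j}\E K_{ij}\le4cRn,\qquad\sum_{i,j}\E I_{ij}\le2cR .
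\end{equation}

\emph{Step 4: the expected count.} Put
$$z_{ij}=a(2iM,2jM)u(\xi^{ij})y,\qquad\Phi_{ij}(\xi')=f(a(M,M)u(\xi')z_{ij}).$$
Then $a(2iM,2jM)u(\xi)y=u(\xi')z_{ij}$, where $\xi'\in[0,1)^2$ is formed from the remaining digits of $\xi$. Hence $\lambda(z_{ij})\ge R^{-4}/3\ge e^{-\delta_0M}$. The function $\Phi_{ij}$ varies by $O(e^{-M/2})=o(V)$ on each grid cell. Therefore
\begin{equation}\label{countPhi}
\E\,\cN_\varepsilon(u(\xi)y,W_{ij})\ge\E\int\Phi_{ij}\,\pi-o(V).
\end{equation}

We first estimate the integral against $\pi_1\otimes\pi_2$. Since $t\log t\ge-1$, discarding the sets where $\pi_1$ or $\pi_2$ exceeds $e^{\delta_0M/4}$ removes mass at most $4(K_{ij}+2)/(\delta_0M)$. Lemma \ref{bilinear} applies to what remains and gives
$$
\int\Phi_{ij}\,\pi_1\otimes\pi_2\ge\Bigl(1-\frac{4(K_{ij}+2)}{\delta_0M}\Bigr)\int f\,dm_X-e^{-\delta_0M/2}.
$$
We have $R/n\le3M$ and $e^{-\delta_0M/2}=o(V)$. So for small $c$, (\ref{telescope}) gives
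\begin{equation}\label{productsum}
\sum_{i,j}\E\int\Phi_{ij}\,\pi_1\otimes\pi_2\ge(1-4\kappa')n^2V .
\end{equation}

To pass to $\pi$, put $t=\kappa'/B$. Jensen's inequality and the bound $0\le t\Phi_{ij}\le\kappa'$ give
$$
-t\int\Phi_{ij}\,\pi\le I_{ij}+\log\int e^{-t\Phi_{ij}}\,\pi_1\otimes\pi_2\le I_{ij}-t(1-\kappa')\int\Phi_{ij}\,\pi_1\otimes\pi_2 .
$$
Together with (\ref{telescope})--(\ref{productsum}), this yields
$$
\E\sum_{i,j}\cN_\varepsilon(u(\xi)y,W_{ij})\ge(1-6\kappa')n^2V-2cRB_0(1+V)/\kappa'.
$$
Now we use $\varepsilon\ge1/R$. It gives $n^2V\asymp\varepsilon R^2\ge R$. As also $n^2\ge R$, we have $R(1+V)\ll n^2V$. If $c$ is small in terms of $\kappa$, the expectation is therefore at least $(1-7\kappa')n^2V$. This contradicts (\ref{bad}).
\end{proof}

\section{Proof of Theorem \ref{structure}}\label{sec3}

\subsection{The entropy function}

Inequalities between vectors $r(Q)$ are meant coordinatewise. By (B1), (B2) and a packing argument, for each fixed $c>0$ we have the following.
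\begin{itemize}
\item[(B4)] If $r(Q)\le r(Q')$, then $B_Q(c\rho)$ is covered by $O_c(e^{T(\per(Q')-\per(Q))})$ right translates of $B_{Q'}(\rho/3)$.
\end{itemize}

\begin{proof}[Proof of (i)]
For compact $Q\subset\Delta$, choose a maximal family of disjoint sets $B_Q(\rho/9)x_i$ with $x_i\in X_T$. The sets $B_Q(\rho/3)x_i$ cover $X_T$. Make them disjoint to obtain a partition $\mathcal P_Q$ of $X_T$. By (B1)--(B3), it has $O(\rho^{-8}e^{T\per(Q)})$ atoms, which is at most $e^{7T}$. Moreover, for $x\in X_T$, the ball $B_Q(\rho)x$ contains the atom $\mathcal P_Q(x)$ and meets $O(1)$ atoms.

Enumerate the finite sets of rational points of $\Delta$, and consider the partitions attached to the first $n=\lfloor\sqrt T\rfloor$ of them. Discard all atoms of $\nu_0$-measure less than $e^{-8T}$. By the pigeonhole principle, there is a set $F_1$ with $\nu_0(F_1)\ge\frac12(9T)^{-n}=e^{-o(T)}$ on which the $n$ functions $\lfloor-\log\nu_0(\mathcal P_Q(x))\rfloor$ are constant.

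Starting from $F_1$, repeatedly delete any atom $P$, of any of the $n$ partitions, that meets the current set in measure less than $\nu_0(F_1)\nu_0(P)/2n$. The final set $F$ has $\nu_0(F)\ge\nu_0(F_1)/2$. In each partition, the atoms meeting $F$ have the same $\nu$-measure up to a factor $e^{o(T)}$. A diagonal subsequence now gives (i) for all finite rational $Q$, with $0\le h(Q)\le\per(Q)$.

For any compact $Q\subset\Delta$ there are finite rational sets $Q'\subset\Delta$ with $r(Q')\ge r(Q)$ and $r(Q')$ arbitrarily close to $r(Q)$. Since $B_{Q'}(\rho)\subset B_Q(\rho)$, (B4) extends (i) to $Q$.
\end{proof}

By (i) and (B4), $h(Q)$ depends only on $r(Q)$, it vanishes on points, and
\begin{equation}\label{lip}
0\le h(Q')-h(Q)\le\per(Q')-\per(Q)\qquad\text{if }r(Q)\le r(Q').
\end{equation}
In particular $h$ is a Lipschitz function of $r(Q)$. Using (B4) and packing again, we get the following for fixed $c$, uniformly in $y\in X$.
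\begin{itemize}
\item[(H1)] $\nu(B_Q(c\rho)y)\le e^{-Th(Q)+o(T)}$.
\item[(H2)] If $r(Q)\le r(Q')$, then $F\cap B_Q(c\rho)y$ is covered by $e^{T(h(Q')-h(Q))+o(T)}$ sets $B_{Q'}(3\rho)x$. The whole of $F$ is covered by $e^{Th(Q')+o(T)}$ such sets.
\end{itemize}

A \emph{wall segment} is a segment in $\fa$ on which $p_i-p_j$ is constant for some $i\ne j$. Part (b) of the next lemma is where the arithmetic of $\SL(3,\Z)$ is used.

\begin{lem}\label{glue}
Let $Q_1,Q_2\subset\Delta$ be compact.
\begin{enumerate}
\item[(a)] If $Q_0\subset Q_1\cap Q_2$ is compact, then $h(Q_1\cup Q_2)+h(Q_0)\le h(Q_1)+h(Q_2)$.
\item[(b)] If $Q_1$ is a wall segment of length at least $42\|q\|>0$ and $Q_2=Q_1+q$, then $h(Q_1\cup Q_2)\le h(Q_1)+h(Q_2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a nonempty set of the form $Y=F\cap B_{Q_1}(3\rho)x_1\cap B_{Q_2}(3\rho)x_2$. We show that in both cases
\begin{equation}\label{Ysmall}
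\nu(Y)\le e^{-Th(Q_1\cup Q_2)+o(T)}.
\end{equation}
The lemma then follows from (H2), by covering $F\cap B_{Q_0}(\rho)x$ in case (a), and $F$ in case (b), with such sets.

Fix $y\in Y$. Each point of $Y$ can be written as $g_1y=g_2y$ with $g_i\in B_{Q_i}(9\rho)$. In case (a), (B3) applied to $Q_0$ gives $g_1=g_2\in B_{Q_1\cup Q_2}(9\rho)$, and (\ref{Ysmall}) follows from (H1).

In case (b) put $w=T\|q\|$. The element $g_1^{-1}g_2$ belongs to
$$\mathcal U=\{U\in G:Uy=y,\ \|U\|_{Q_1}\le16e^w\}.$$
If two points of $Y$ give the same element $g_1^{-1}g_2=g_1'^{-1}g_2'$, then $g_1'g_1^{-1}=g_2'g_2^{-1}\in B_{Q_1\cup Q_2}(27\rho)$. By (H1), it therefore suffices to prove that $\#\mathcal U=e^{o(T)}$.

After permuting coordinates and conjugating by a diagonal matrix, we may assume that $TQ_1=\{t(1,1,-2):|t|\le\Lambda\}$ with $\Lambda\ge7w$, and that $\lambda(a_py)\ge T^{-3}$ on this segment. We claim that
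\begin{equation}\label{invertible}
My\subset y,\quad M\ne0,\quad\|M\|_{Q_1}\le e^{3w}\qquad\Longrightarrow\qquad\det M\ne0
\end{equation}
for real $3\times3$ matrices $M$. Otherwise $M$ or its adjugate is a matrix $M'$ of rank one with $M'y\subset y$ and $\|M'\|_{Q_1}\le e^{6w}$. Let $v$ generate $y\cap M'\R^3$. For $p\in TQ_1$, the matrix $a_pM'a_{-p}$ sends some vector of the basis of $a_py$ from (B3) to a nonzero integer multiple of $a_pv$. Hence $\|a_pv\|_\infty\ll e^{6w}T^6$. Using both endpoints of $TQ_1$, we find $\|v\|_\infty\ll e^{6w-\Lambda}T^6$. This contradicts $\lambda(y)\ge T^{-3}$ and proves (\ref{invertible}).

Let $U,U'\in\mathcal U$ and $M=UU'-U'U$. Then $\|M\|_{Q_1}\le e^{3w}$ for large $T$. The third row of $M$ is $O(e^{3w-3\Lambda})$. For its first two entries this follows from the norm bound, and for the last from
$$M_{33}=\sum_{i=1}^2(U_{3i}U'_{i3}-U'_{3i}U_{i3}).$$
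So the integer $\det M$ is $O(e^{9w-3\Lambda})$ and vanishes. By (\ref{invertible}), $M=0$. Thus the elements of $\mathcal U$ commute.

Suppose that $\mathcal U$ contains some $U\ne1$. By (\ref{invertible}) applied to $U\pm1$, the characteristic polynomial of $U$ has no root $\pm1$, so it is irreducible over $\Q$. The centralizer of $U$ in ${\rm End}(y\otimes\Q)$ is then the cubic field $\Q[U]$. Hence $\mathcal U$ consists of units of this field, and the logarithms of the absolute values of their conjugates are $O(w)$. Only finitely many algebraic integers of degree at most $3$ have all conjugates bounded by $e$. So each unit cube in logarithmic space contains $O(1)$ units, uniformly in the field. Therefore $\#\mathcal U\ll w^3$.
\end{proof}

\subsection{Differentiation of the entropy function}

Let $\mathcal C\subset\R^6$ be the open convex cone defined by $r_{ik}<r_{ij}+r_{jk}$ for all distinct $i,j,k$. For $r\in\overline{\mathcal C}$, the set $Q(r)=\{p:p_i-p_j\le r_{ij}\text{ for all }i\ne j\}$ satisfies $r(Q(r))=r$. Conversely, $r(Q)\in\overline{\mathcal C}$ for every compact $Q$. For $r\in\mathcal C$ we call $Q(r)$ a \emph{hexagon}. Its \emph{$ij$-side} lies on the line $p_i-p_j=r_{ij}$ and has positive length.

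For a hexagon $Q\subset\Delta^\circ$, let $\partial_{ij}h(Q)\in[0,1]$ be the upper right derivative of $h$ in the variable $r_{ij}$. Lemma \ref{glue}(a) has two consequences. First,
\begin{equation}\label{mono}
\partial_{ij}h(Q')\le\partial_{ij}h(Q)\qquad\text{if }Q\subset Q'\text{ and }r_{ij}(Q)=r_{ij}(Q').
\end{equation}
Second, when several $r_{ij}$ are increased slightly, the increase of $h$ is at most the sum of the separate increases. So if a hexagon $P$ contains $0$ and $q+\ell P\subset\Delta^\circ$, then
\begin{equation}\label{grow}
h(q+\ell P)\le\ell\int_0^1\sum_{i\ne j}r_{ij}(P)\,\partial_{ij}h(q+t\ell P)\,dt .
\end{equation}

Put $w_{ij}=(e_i-e_j)/2$ and $D_{ij}(p,\ell)=D(p-\ell w_{ij},\ell)$. The point $p$ is the midpoint of the $ij$-side of this ball, and the ball contains the half $\{q:q_i-q_j\le p_i-p_j\}$ of $D(p,\ell/2)$. For $p\in\fa$ and $\ell>0$ define
$$
\theta_{ij}^\ell(p)=\begin{cases}\partial_{ij}h(D_{ij}(p,\ell))&\text{if }D(p,2\ell)\subset\Delta^\circ,\\0&\text{otherwise.}\end{cases}
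$$
This is a Borel function of $(p,\ell)$. By (\ref{mono}) it increases as $\ell\downarrow0$; call the limit $\theta_{ij}^0(p)$. If $p$ lies on the line through the $ij$-side of a hexagon $Q\subset\Delta^\circ$, then (\ref{mono}) also gives
\begin{align}
\theta_{ij}^\ell(p)&\le\partial_{ij}h(Q)&&\text{if }Q\subset D(p,\ell/2),\label{T1}\\
\theta_{ij}^\ell(p)&\ge\partial_{ij}h(Q)&&\text{if }D_{ij}(p,\ell)\subset Q\text{ and }D(p,2\ell)\subset\Delta^\circ.\label{T2}
\end{align}
In particular, by (\ref{T1}), entropy propagates along walls:
\begin{equation}\label{T3}
\theta_{ij}^\ell(p)\le\theta_{ij}^{\ell/8}(p')\qquad\text{if }p_i-p_j=p_i'-p_j'\text{ and }\|p-p'\|\le\ell/4 .
\end{equation}

\begin{lem}\label{blowup}
For almost every $p\in\Delta^\circ$ and every compact $Q\subset\fa$,
\begin{equation}\label{linear}
\lim_{\ell\downarrow0}\frac{h(p+\ell Q)}\ell=\sum_{i\ne j}\theta_{ij}^0(p)\,r_{ij}(Q).
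\end{equation}
\end{lem}

\begin{proof}
Let $p$ be a Lebesgue point of all the functions $\theta^0_{ij}$ and $\theta_{ij}^{1/n}$, $n\in\N$. Put $h_\ell(r)=h(p+\ell Q(r))/\ell$. The midpoint $m_{ij}(r)$ of the $ij$-side of $Q(r)$ is given by a surjective linear map $\R^6\to\fa$. Fix $n$ and a bounded part of $\mathcal C$. For small $\ell$, (\ref{T1}) and (\ref{T2}) give
$$
\theta_{ij}^{1/n}(p+\ell m_{ij}(r))\le\frac{\partial h_\ell}{\partial r_{ij}}(r)\le\theta_{ij}^0(p+\ell m_{ij}(r))
$$
almost everywhere on it. Letting $\ell\to0$ and then $n\to\infty$, we see that $\partial h_\ell/\partial r_{ij}\to\theta_{ij}^0(p)$ in $L^1$ on bounded sets. The functions $h_\ell$ are uniformly Lipschitz and vanish at $0$. So they converge locally uniformly on $\overline{\mathcal C}$ to the asserted linear function.
\end{proof}

\subsection{The local entropy is zero or maximal}

Write $|A|_\delta$ for the least number of balls of radius $\delta$ that cover $A$. We use Bourgain's projection theorem \cite{Bou10}, in the form given by He \cite[Theorem 1]{He20}.

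\begin{thm}[Bourgain]\label{bourgain}
Given $0<\sigma<2$ and $\kappa>0$, there is $\epsilon_0>0$ such that the following holds for small $\delta$. Let $A$ be a subset of the unit disc and $\mu$ a probability measure on $[-1,1]$. Suppose that $|A|_\delta\ge\delta^{-\sigma+\epsilon_0}$, and that all discs $B$ and intervals $I$ of radius $r\ge\delta$ satisfy
$$|A\cap B|_\delta\le\delta^{-\epsilon_0}r^\kappa|A|_\delta,\qquad\mu(I)\le\delta^{-\epsilon_0}r^\kappa .$$
Then, for all $b$ outside a set of $\mu$-measure at most $\delta^{\epsilon_0}$, every $A'\subset A$ with $|A'|_\delta\ge\delta^{\epsilon_0}|A|_\delta$ satisfies $|\{c-ab:(a,c)\in A'\}|_\delta\ge\delta^{-\sigma/2-\epsilon_0}$.
\end{thm}

Fix a point $p$ at which (\ref{linear}) holds, and abbreviate $\theta_{ij}=\theta_{ij}^0(p)$.

\begin{lem}\label{high}
If $i,j,k$ are distinct and $\theta_{ij},\theta_{jk}>0$, then $\theta_{ik}=1$ or $\theta_{ik}>\theta_{ij}$.
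\end{lem}

\begin{proof}
The argument is symmetric in the indices, so take $(i,j,k)=(1,2,3)$. We may assume that $\sigma=\theta_{12}+\theta_{13}<2$. Let $\epsilon_0$ be given by Theorem \ref{bourgain} for $\sigma$ and $\kappa=\min\{\sigma,\theta_{23}\}$. Let $\zeta$ be the reciprocal of a large integer.

For $u,v,w\in[0,1]\cap\zeta\Z$ with $w\le u+v$, let $Q_{uvw}=Q(r)$, where
$$(r_{12},r_{23},r_{13})=(u,v,w),\qquad r_{21}=r_{32}=r_{31}=1 .$$
This $r$ lies in $\overline{\mathcal C}$. Fix $\ell$ so small that, for each of these finitely many sets, the quotient in (\ref{linear}) is within $\zeta$ of its limit. Put $\delta=e^{-\ell T}$. The symbols $\lessapprox$ and $\gtrapprox$ will hide factors $\delta^{-O(\zeta)}$, with absolute constants in the exponent. They absorb powers of $\rho$, since $\rho=\delta^{o(1)}$.

Fix $x_0\in F$. Let $F'=F\cap B_{p+\ell Q_{000}}(\rho)x_0$, and let $\nu'$ be the normalized restriction of $\nu$ to $F'$. For $x\in F'$, Gaussian elimination gives
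$$
a_{Tp}x=g^-n\,a_{Tp}x_0,\qquad n=\begin{pmatrix}1&a&c\\0&1&b\\0&0&1\end{pmatrix},\qquad a,b,c=O(\rho).
$$
Here $g^-$ is lower triangular, with diagonal entries $1+O(\rho)$ and entries $O(\rho\delta)$ below the diagonal. So $g^-\in B_{\ell Q_{uvw}}(O(\rho))$ for all $u,v,w$.

For two points $x,x'\in F'$, the entries of $n'n^{-1}$ above the diagonal are $a'-a$, $b'-b$ and $c'-c-(a'-a)b$. By (B1) and (B3), a subset of $F'$ therefore lies in a ball $B_{p+\ell Q_{uvw}}(O(\rho))y$ if and only if any two of its points satisfy
$$
|a'-a|\ll\rho\delta^u,\qquad|b'-b|\ll\rho\delta^v,\qquad|c'-c-(a'-a)b|\ll\rho\delta^w .
$$
Call such a subset a \emph{$(u,v,w)$-set}, and put $\psi(u,v,w)=\theta_{12}u+\theta_{23}v+\theta_{13}w$. By (i), (H1) and (H2):
\begin{itemize}
\item a $(u,v,w)$-set has $\nu'$-measure $\lessapprox\delta^{\psi(u,v,w)}$;
\item if $(u',v',w')\ge(u,v,w)$, it is covered by $\lessapprox\delta^{\psi(u,v,w)-\psi(u',v',w')}$ sets that are $(u',v',w')$-sets.
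\end{itemize}

Let $A$ be the set of values of $(a,c)$ on $F'$, and let $\mu$ be the law of $b$ under $\nu'$. We cover $(u,0,u)$-sets by $(1,0,1)$-sets, and we use the measure bound for $(0,v,0)$-sets. For discs $B$ and intervals $I$ of radius $r\in[\delta,1]$ this gives
\begin{equation}\label{nonconc}
|A\cap B|_\delta\lessapprox r^\sigma\delta^{-\sigma},\qquad\mu(I)\lessapprox r^{\theta_{23}} .
\end{equation}

Divide $\R$ into intervals of length $\delta$. Covering $F'$ by $(0,1,0)$-sets shows that $\mu$ is carried by $\lessapprox\delta^{-\theta_{23}}$ of them. So the intervals $I$ with $\mu(I)\gtrapprox\delta^{\theta_{23}}$ carry at least half of $\mu$. For such an $I$, let $A_I$ be the set of values of $(a,c)$ at the points of $F'$ with $b\in I$. The measure bound for $(1,1,1)$-sets gives
\begin{equation}\label{AI}
|A_I|_\delta\gtrapprox\delta^{-\sigma}.
\end{equation}
Covering $(0,1,0)$-sets by $(0,1,1)$-sets gives, for every $b_0\in I$,
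$$|\{c-ab_0:(a,c)\in A_I\}|_\delta\lessapprox\delta^{-\theta_{13}}.$$

If $\zeta$ is small in terms of $\epsilon_0$, then (\ref{nonconc}) and (\ref{AI}) verify the hypotheses of Theorem \ref{bourgain}, with $A'=A_I$. Since these intervals carry half of $\mu$, one of them contains a nonexceptional $b_0$. Thus $\theta_{13}+O(\zeta)\ge\sigma/2+\epsilon_0$. For small $\zeta$ this gives $\theta_{13}>\theta_{12}$.
\end{proof}

\begin{proof}[Proof of (ii) and (iii)]
Apply (\ref{linear}) to one-point sets. It gives $\sum\theta_{ij}(q_i-q_j)=0$ for all $q\in\fa$, that is, $\sum_j\theta_{ij}=\sum_j\theta_{ji}$ for each $i$. So the directed graph on $\{1,2,3\}$ whose edges are the pairs $ij$ with $\theta_{ij}>0$ is a union of cycles. Suppose that it has an edge.

It cannot consist of a single cycle $i\to j\to i$. In that case the right side of (\ref{linear}) would be $\theta_{ij}(r_{ij}(Q)+r_{ji}(Q))$. This vanishes on every segment on which $q_i-q_j$ is constant, but not on the union of two such segments on different lines. That contradicts Lemma \ref{glue}(b).

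So the graph is strongly connected, and Lemma \ref{high} shows that all six $\theta_{ij}$ are positive. Applying that lemma with $\theta_{ik}$ the smallest of the six shows that they all equal $1$. This proves (ii) with $E=\{\theta_{12}^0=1\}$. It also shows that
\begin{equation}\label{belowE}
\theta_{ij}^\ell\le\theta_{ij}^0=1_E\quad\text{almost everywhere.}
\end{equation}

For (iii), consider the Lipschitz function $s\mapsto h(\{(s',r-s'):0\le s'\le s\})$. By Lemma \ref{glue}(a), its increments are bounded by the values of $h$ on the added segments. The segment from $0$ to $(0,1,-1)$ has $\per=4$. So by (ii) and Fubini's theorem, for almost every $r$ the derivative is at most $4\cdot1_E(s,r-s)$ for almost every $s$.
\end{proof}

\subsection{The superlinear estimate}

It remains to prove (iv). The idea is that entropy carried by one family of walls forces comparable entropy on the other two, at every scale. When $E$ is sparse, long walls from different families rarely cross, so new entropy must appear on shorter walls.

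In this subsection all implied constants are absolute. We write $\av_D$ for the mean value over $D$, and $\Theta^\ell=\sum_{i\ne j}\theta_{ij}^\ell$. Given $ij$, the symbol $\sum'$ denotes the sum over the four pairs $kl$ with $\{k,l\}\ne\{i,j\}$.

\begin{lem}\label{local}
For all $p\in\fa$, $\ell>0$ and $0<\delta\le1$,
$$
\av_{D(p,\ell)}\theta_{ij}^{300\ell}\ll\int_0^1\av_{D(p,300\ell)}\Bigl(\delta\,\Theta^{\delta t\ell}+{\sum}'\theta_{kl}^{\delta t\ell}\Bigr)dt .
$$
\end{lem}

\begin{proof}
We may assume that $D(p,300\ell)\subset\Delta^\circ$, since otherwise the left side is zero. For $|y|\le\ell$, let $Q_y\subset D(p,5\ell)$ be the hexagon obtained from $D_{ij}(p,2\ell)$ by adding $y$ to $r_{ij}$. If $q\in D(p,\ell)$ and $q_i-q_j=p_i-p_j+y$, then $\theta_{ij}^{300\ell}(q)\le\partial_{ij}h(Q_y)$ by (\ref{T1}). Integrating in $y$, we get
\begin{equation}\label{localA}
\av_{D(p,\ell)}\theta_{ij}^{300\ell}\ll h(D(p,5\ell))/\ell .
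\end{equation}

Let $v\in\fa$ be a unit vector with $v_i=v_j$. Put $S=\{tv:|t|\le252\}$ and $P=S+D(0,\delta)$. For $q\in D(p,\ell)$ let $q^\pm=q\pm6\ell w_{ij}$. The convex hull of the two wall segments $q^\pm+\ell S$ contains $D(q,6\ell)\supset D(p,5\ell)$. These segments have length $504\ell=42\cdot12\ell$, so Lemma \ref{glue}(b) gives
$$
h(D(p,5\ell))\le h(q^++\ell P)+h(q^-+\ell P).
$$
The hexagon $P$ has $r_{ij}(P)=r_{ji}(P)=\delta$, and its other four parameters are at most $253$. The midpoint $m_{kl}$ of each side satisfies $D_{kl}(m_{kl},\delta)\subset P$. By (\ref{grow}) and (\ref{T2}),
$$
h(q^\pm+\ell P)\le\ell\int_0^1\sum_{k\ne l}r_{kl}(P)\,\theta_{kl}^{\delta t\ell}(q^\pm+t\ell m_{kl})\,dt .
$$
Average over $q\in D(p,\ell)$ and combine with (\ref{localA}).
\end{proof}

We apply this lemma at scales adapted to the density of $E$. For $u>0$ put
$$
\sigma_u(p)=\sup\Bigl(\{0\}\cup\bigl\{r-\|p-q\|:\ q\in\fa,\ r>0,\ |E\cap D(q,r)|\ge u^2r^2\bigr\}\Bigr).
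$$
This function is $1$-Lipschitz. Enlarging the radius $r$ by a factor $K\ge1$ gives the first of the bounds
\begin{equation}\label{scales}
\sigma_{Ku}\le\sigma_u/K,\qquad\sigma_u\le|E|^{1/2}/u ,
\end{equation}
and the second is immediate. If $u<1$, then $\sigma_u>0$ at every density point of $E$. Define
$$I(u)=\int_\fa\Theta^{\sigma_u(p)}(p)\,dp .$$
By (\ref{belowE}), $I(u)\le6|E|$.

We need one more observation. If $\sigma\ge0$ is $1$-Lipschitz, $0<c\le1/2$ and $\phi\ge0$, then
\begin{equation}\label{fubini}
\int_{\{\sigma>0\}}\Bigl(\av_{D(p,c\sigma(p))}\phi\Bigr)dp\asymp\int_{\{\sigma>0\}}\phi .
\end{equation}
Indeed, for fixed $q$ the set of $p$ with $q\in D(p,c\sigma(p))$ lies between $D(q,\frac23c\sigma(q))$ and $D(q,2c\sigma(q))$, and $\sigma(p)\asymp\sigma(q)$ on it. So (\ref{fubini}) follows from Fubini's theorem.

\begin{lem}\label{contract}
There are absolute constants $K>1$ and $0<\vartheta<1$ such that
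$$
I(u)\le\vartheta\int_0^1I(K^2u/t)\,dt\qquad\text{for }0<u<1/K .
$$
\end{lem}

\begin{proof}
Let $K\ge900$; the implied constants below do not depend on $K$. Put $\sigma=\sigma_u$, $\sigma'=\sigma_{Ku}$ and $\Omega=\{\sigma'>0\}$. The set $\Omega$ contains almost all of $E$. Define
$$
f_{ij}(p)=\theta_{ij}^{\sigma(p)}(p),\qquad g_{ij}(p)=\int_0^1\theta_{ij}^{\sigma_{K^2u/t}(p)}(p)\,dt,
$$
and let $f=\sum f_{ij}$ and $g=\sum g_{ij}$. Then $f_{ij}\le g_{ij}\le1_E$ almost everywhere. We must show that $\int f\le\vartheta\int g$.

For $p\in\Omega$, let $A_0\phi(p)$ and $A\phi(p)$ be the mean values of $\phi$ over $D(p,\sigma'(p)/600)$ and $D(p,\sigma'(p)/2)$ respectively. Apply Lemma \ref{local} with $\ell=\sigma'(p)/600$ and $\delta=900/K$. On the larger ball, (\ref{scales}) gives $\sigma\ge300\ell$ and $\sigma_{K^2u/t}\le t\sigma'/K\le\delta t\ell$. Since $\sum'g_{kl}\le g-f+\sum'f_{kl}$, we obtain
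$$
A_0f_{ij}\ll A(K^{-1}g+g-f)+{\sum}'Af_{kl}.
$$
Trivially also $A_0f_{ij}\ll Af_{ij}$. The minimum of two nonnegative numbers is at most their geometric mean, so
$$
A_0f_{ij}\ll A(K^{-1}g+g-f)+{\sum}'(Af_{ij}\cdot Af_{kl})^{1/2}.
$$
Integrate over $\Omega$, use (\ref{fubini}), and sum over $ij$:
\begin{equation}\label{hole}
\int f\ll\int(g-f)+K^{-1}\int g+\sum_{i\ne j}{\sum}'\int_\Omega(Af_{ij}\cdot Af_{kl})^{1/2}.
\end{equation}

We claim that for $\{i,j\}\ne\{k,l\}$,
\begin{equation}\label{cross}
\int_\Omega(Af_{ij}\cdot Af_{kl})^{1/2}\ll K^{-2/3}\int g .
\end{equation}
Fix $p_0$ with $\ell_0=\sigma(p_0)>0$, and put $D=D(p_0,\ell_0/100)$ and $D'=D(p_0,\ell_0/50)$. On $D'$ we have $|\sigma-\ell_0|\le\ell_0/50$.

First we show that $\Omega$ is sparse in $D$. Each $p\in\Omega\cap D$ lies in a ball $D(q,r)$ with $|E\cap D(q,r)|\ge K^2u^2r^2$. For such a ball $(K-1)r\le\sigma(p)$, so it is contained in $D(p_0,2\ell_0)$. By the definition of $\sigma(p_0)$ we have $|E\cap D(p_0,2\ell_0)|<4u^2\ell_0^2$. The $5r$-covering lemma therefore gives
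\begin{equation}\label{sparse}
|\Omega\cap D|\ll K^{-2}|D| .
\end{equation}

Next we bound $f_{ij}$ by a function of one variable. By (\ref{T3}) and (\ref{scales}), $f_{ij}(q)\le g_{ij}(q')$ whenever $q,q'\in D'$ and $q_i-q_j=q_i'-q_j'$. Let $\phi_{ij}(y)$ be the mean of $g_{ij}$ over the chord $\{q\in D':q_i-q_j=y\}$, and zero if the chord is empty. Nonempty chords are parallel to a side of $D'$, so they have length $\asymp\ell_0$. Thus
$$
f_{ij}(q)\le\phi_{ij}(q_i-q_j)\quad(q\in D'),\qquad\ell_0^{-1}\int\phi_{ij}\ll\av_{D'}g .
$$
For $p\in\Omega\cap D$ the ball $D(p,\sigma'(p)/2)$ lies in $D'$. Hence $Af_{ij}(p)\ll\phi_{ij}^*(p_i-p_j)$, where $\phi^*$ is the Hardy--Littlewood maximal function on $\R$. By the weak type $(1,1)$ inequality, the mean of $(\phi_{ij}^*)^{3/4}$ over an interval of length $\asymp\ell_0$ is $\ll(\av_{D'}g)^{3/4}$.

The same holds for $kl$, and $p_i-p_j$ and $p_k-p_l$ are independent coordinates on $\fa$. Therefore
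$$
\av_D\,1_\Omega\,(Af_{ij}\cdot Af_{kl})^{3/4}\ll\Bigl(\av_{D'}g\Bigr)^{3/2}.
$$
H\"older's inequality with exponents $3$ and $3/2$, together with (\ref{sparse}), now gives
$$
\av_D\,1_\Omega\,(Af_{ij}\cdot Af_{kl})^{1/2}\ll K^{-2/3}\av_{D'}g .
$$
Integrating over $p_0\in\{\sigma>0\}$, which contains $\Omega$, and using (\ref{fubini}) on both sides proves (\ref{cross}).

By (\ref{hole}) and (\ref{cross}), there is an absolute $C_3$ with
$$\int f\le C_3\int(g-f)+C_3K^{-2/3}\int g .$$
Choose $K$ with $C_3K^{-2/3}\le1/2$. The lemma follows with $\vartheta=(C_3+\frac12)/(C_3+1)$.
\end{proof}

\begin{proof}[Proof of (iv)]
Choose $0<\eta<1/4$ with $\vartheta K^{4\eta}\le1-2\eta$. We claim that
$$I(u)\le6|E|(Ku)^{2\eta}\qquad\text{for all }u>0 .$$
This is clear for $u\ge1/K$. If it holds for $u\ge u_0$, then Lemma \ref{contract} gives it for $u\ge u_0/K^2$. This proves the claim.

Take $u=|E|^{1/2}/\ell$, so that $\sigma_u\le\ell$ by (\ref{scales}). We obtain
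\begin{equation}\label{decay}
\int_\fa\Theta^\ell\ll|E|^{1+\eta}\ell^{-2\eta}\qquad\text{for all }\ell>0 .
\end{equation}
When $|E|=0$, this holds by (\ref{belowE}).

Suppose that $D(p,7\ell)\subset\Delta^\circ$. For $q\in D(p,\ell)$, (\ref{grow}) and (\ref{T2}) give
$$
h(D(p,\ell))\le h(D(q,2\ell))\le2\ell\int_0^1\sum_{i\ne j}\theta_{ij}^{2t\ell}(q+2t\ell w_{ij})\,dt .
$$
Averaging over $q$ and using (\ref{decay}), we get $h(D(p,\ell))\ll\ell^{-1-2\eta}|E|^{1+\eta}$.

A compact convex set $Q\subset\Delta^\circ$ is covered by finitely many such balls, chosen in terms of $Q$ alone and ordered so that each meets the union of its predecessors. By Lemma \ref{glue}(a), $h(Q)$ is at most the sum of the values of $h$ on these balls. This proves (iv), and completes the proof of Theorem \ref{structure}.
\end{proof}

\end{document}
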